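\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\hF}{\widehat{\mathcal F}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\ob}{\mathbf o}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\KL}{KL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Random walks on random walks:\\ a speed in every dimension and diffusive limits from dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

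\begin{document}
\maketitle

\begin{abstract}
The \emph{random walk on random walks} moves on $\Z^d$ with one of two finite-range jump laws, according to whether its current site is occupied by a particle from a Poisson system of independent random walks. We prove a strong law of large numbers in every dimension $d\ge1$, at every density and for all jump laws. For $d\ge3$ we prove exponential large deviation bounds, which can fail when $d\le2$, and an annealed functional central limit theorem. The latter is also quenched if the jump laws are non-degenerate. In this generality the law of large numbers and the large deviation bounds were known for $d\ge5$, and the annealed central limit theorem for $d\ge9$. On $\Z$, our law of large numbers includes the critical density left open by earlier work.
\end{abstract}

\tableofcontents

\section{Introduction}

A random walk in a dynamic random environment is expected to behave like an ordinary random walk when the environment forgets its past quickly. Conservative particle systems forget slowly, since a particle that the walker has met may return much later. In low dimensions, simulations suggest that this memory can produce anomalous fluctuations \cite{AT}.

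The basic example is the random walk on random walks (RWRW) model, introduced in \cite{dHKS}, whose environment is a Poisson system of independent random walks with density $\lambda$. The first limit theorems concerned perturbative regimes, such as high or low density, in which the walker outruns the particles \cite{HHSST,BHSST19,BHSST20}.

Two lines of work go beyond these regimes. For nearest-neighbour jumps on $\Z$, the law of large numbers is known at all densities but at most one \cite{HKT,CKR,CP}. Whether it holds at the remaining critical density is stated as an open question by Conchon-Kerjan and Palaniappan \cite[Section 1.2]{CP}. For arbitrary finite-range jumps and arbitrary density, Bethuelsen and V\"ollering \cite{BV} obtained the law of large numbers and exponential large deviation bounds for $d\ge5$. They also obtained the annealed functional central limit theorem for $d\ge9$, and a version with a slowly varying correction for $d\ge5$. They announced improvements of the thresholds $5$ and $9$ to $4$ and $5$, and suggested that $d\ge3$ might be reachable.

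In Theorem \ref{thm:main} we prove the law of large numbers for all $d\ge1$, which in particular answers the question in \cite{CP}. We also prove the exponential bounds for all $d\ge3$, and show that this range is optimal. In Theorem \ref{thm:clt} we obtain annealed and quenched functional central limit theorems for all $d\ge3$.

The law of large numbers combines a planar zero--one law, which we take from Holmes and Salisbury \cite{HS}, with a count of ladder times in the spirit of Zerner \cite{Z}. For $d\ge3$ we follow \cite{BV} in studying the mixing of the local environment process. We give up the uniformity over all pasts required there, and we measure the influence of the past by relative entropy. This influence then only needs to be square summable, a principle known from the theory of $g$-measures \cite{JO,JOP}.

\subsubsection*{Outline of the paper}
Section \ref{sec:model} contains the model and the results, and Section \ref{sec:outline} the main steps of the proofs. Section \ref{sec:env} collects properties of the environment. The remaining sections treat the law of large numbers, mixing, large deviations and the central limit theorems. No result of \cite{BV} is used.

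\section{The model and the main results}\label{sec:model}

Fix $d\ge1$, $\lambda>0$ and a finitely supported probability measure $p$ on $\Z^d$ with mean $b$ and invertible covariance matrix. We assume neither symmetry nor aperiodicity. At time $0$, place independent $\Poi(\lambda)$ numbers of particles on the sites of $\Z^d$, and let them perform independent discrete-time random walks with step law $p$. Let $N_t(x)$ be the number of particles at $x$ at time $t$, and set $\omega_t(x)=\one\{N_t(x)\ge1\}$.

Let $\alpha(0,\cdot)$ and $\alpha(1,\cdot)$ be finitely supported probability measures on $\Z^d$ with means $u_0$ and $u_1$, and let $\cR$ be the union of their supports. Under the \emph{quenched} law $P_\omega$, the walker is the Markov chain with $X_0=0$ and
\[
P_\omega(X_{t+1}=x+z\mid X_t=x)=\alpha(\omega_t(x),z).
\]
The \emph{annealed} law $P$ is the joint law of the particles and the walker.

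\begin{thm}\label{thm:main}
Consider the RWRW model on $\Z^d$ with any density $\lambda>0$.
\begin{itemize}
\item[a)] Strong law of large numbers: for every $d\ge1$ there is $v\in\R^d$ such that $X_t/t\to v$, $P$-almost surely and in $L^1$.
\item[b)] Large deviation bounds: if $d\ge3$, then for every $\eps>0$ there are $C,c>0$ such that
\[
P(|X_t/t-v|>\eps)\le Ce^{-ct}\qquad\text{for all }t\ge1.
\]
\item[c)] Sharpness: if $d\le2$ and $u_0=b\neq u_1$, then $v\ne b$ and $P(|X_t/t-b|\le\eps)\ge e^{-o(t)}$ for every $\eps>0$.
\end{itemize}
\end{thm}

Parts a) and b) extend \cite[Theorem 2.1]{BV}. The slow-down in c) is of the kind found in \cite{CG,AHR}, and was anticipated in \cite{BV}.

As in \cite{BV}, the walker is called \emph{truly $d$-dimensional} if both jump laws have invertible covariance matrices. Put $B^n_s=n^{-1/2}(X_{\lfloor ns\rfloor}-\lfloor ns\rfloor v)$ for $s\in[0,1]$.

\begin{thm}\label{thm:clt}
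Consider the RWRW model on $\Z^d$, $d\ge3$, with any density $\lambda>0$.
\begin{itemize}
\item[a)] Annealed functional central limit theorem: under $P$, the process $B^n$ converges in law, in the Skorohod topology, to a Brownian motion with a deterministic covariance matrix $\Sigma$. Moreover, $e^{\top}\Sigma e=0$ if and only if $z\mapsto e\cdot z$ is constant on $\cR$.
\item[b)] Quenched functional central limit theorem: if the walker is truly $d$-dimensional, then the same convergence holds under $P_\omega$ for almost every $\omega$.
\end{itemize}
\end{thm}

Part a) extends \cite[Theorem 2.2]{BV}. Some non-degeneracy is needed in b), since $X$ is a function of $\omega$ when both jump laws are point masses.

\begin{rem}
We prove nothing about fluctuations when $d\le2$. In particular, we do not show that the range of dimensions in Theorem \ref{thm:clt} is optimal, although anomalous fluctuations have been predicted in low dimensions when $v=b$. Nor do we identify the value of $v$ at the critical density on $\Z$.
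\end{rem}

\section{Outline of the proofs of the main results}\label{sec:outline}

Let $R\ge1$ bound the length of all steps of the particles and the walker. Constants $C,c>0$ may depend on the model and may change from line to line. We write $\|\cdot\|_q$ for the $L^q$ norm, and call powers of two \emph{dyadic}.

Let $I_n=\sum_{t<n}\omega_t(X_t)$. By the strong law for martingales with bounded increments,
\begin{equation}\label{eq:XI}
X_n=nu_0+I_n(u_1-u_0)+o(n)\qquad\text{almost surely.}
\end{equation}
The next two statements hold for all $d\ge1$ and are proved in Section \ref{sec:lln}.

\begin{lem}[Zero--one law]\label{lem:01}
Both $\liminf I_n/n$ and $\limsup I_n/n$ are almost surely constant.
\end{lem}

\begin{prop}\label{prop:ladder}
Let $e\in\R^d$, $w>e\cdot b$ and $Z_t=e\cdot X_t-wt$. If $\inf_tZ_t=-\infty$ almost surely, then $\limsup Z_n/n\le0$ almost surely.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}a)]
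By \eqref{eq:XI} we may assume $u_0\ne u_1$. Suppose that the two constants in Lemma \ref{lem:01} differ. For $e=\pm(u_1-u_0)$, the lower and upper limits of $e\cdot X_n/n$ are then constants $v_-<v_+$. For at least one choice of sign, $v_+>e\cdot b$. Choose $w$ with $\max(v_-,e\cdot b)<w<v_+$. Then $\inf Z_t=-\infty$ and $\limsup Z_n/n>0$ almost surely, contradicting Proposition \ref{prop:ladder}. Thus $I_n/n$ converges to a constant, and \eqref{eq:XI} gives almost sure convergence. Convergence in $L^1$ follows by boundedness.
\end{proof}

For $d\ge3$ we study the \emph{local environment process} $\xi_t=(\omega_t(X_t),X_{t+1}-X_t)$. A particle is \emph{met} at time $s$ if it is then at $X_s$. We use two filtrations.
\begin{itemize}
\item The \emph{history} $\F_t$ records $X_0,\dots,X_t$ and, for each non-empty $J\subset\{0,\dots,t-1\}$, the number of particles whose set of meeting times before $t$ is $J$.
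\item Given $\tau\in\N_0\cup\{\infty\}$, let $X'$ be a second walker in the same environment. It equals $X$ up to time $\tau$ and afterwards jumps independently of $X$, given $\omega$. The \emph{extended history} $\hF_t$ records both paths up to time $t$, and the trajectories on $[0,t-1]$ of all particles met by either walker before time $t$.
\end{itemize}

\begin{thm}[Polynomial mixing]\label{thm:mix}
Let $d\ge3$. There are a shift-invariant law $P^*$ and $c>0$ such that
\[
\phi_t(n):=\big\|P(\xi_{[t+n,\infty)}\in\cdot\mid\F_t)-P^*\big\|_{TV}
\]
satisfies $\|\phi_t(n)\|_q\le C_qn^{-c}$ for all $q\ge1$, $t\ge0$ and $n\ge1$. The same holds with $\hF_t$ in place of $\F_t$, uniformly in $\tau$.
\end{thm}

Since $c$ does not depend on $q$, Markov's inequality gives, after halving $c$,
\begin{equation}\label{eq:typ}
P(\phi_t(n)>n^{-c})\le C_qn^{-q}\qquad\text{for every }q.
\end{equation}
Also $EX_n/n$ converges to the mean jump under $P^*$, which therefore equals $v$. We write
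\[
S_{t,n}=X_{t+n}-X_t-nv .
\]
Theorem \ref{thm:mix} is proved in Section \ref{sec:mix}. From it we derive Theorem \ref{thm:main}b) in Section \ref{sec:ld}, which also contains the proof of part c), and Theorem \ref{thm:clt} in Section \ref{sec:clt}.

\begin{rem}
A worst-case past shifts the particle density $t$ steps later by order $t^{1-d/2}$, which is summable only for $d\ge5$. For the pasts that the walker typically produces, cancellations reduce the shift to $O(t^{-2/3})$ for all $d\ge3$. This bound is square summable, which suffices for an entropy estimate.
\end{rem}

\section{Properties of the environment}\label{sec:env}

\subsection{Conditioning on the history}

Extend the particles to negative times. Their trajectories form a Poisson point process $\eta$ whose law is invariant under space-time shifts. The trajectories through a given space-time point have total intensity $\lambda$. From that point they move with step law $p$ forwards and, independently, with step law $p(-\,\cdot)$ backwards.

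A \emph{state} $A=(H,(\mu_i))$ consists of a finite set $H\subset\Z^d\times\{-1,-2,\dots\}$, with at most two points at each time, and finitely many probability measures $\mu_i$ on $\Z^d$. Under $P^A$ the particles are the trajectories of $\eta$ that avoid $H$, together with independent \emph{old} particles $Y^i$. The particle $Y^i$ has law $\mu_i$ at time $-1$ and then moves with step law $p$. The walker starts from $0$ at time $0$, and its history also records the meeting times of each old particle. The empty state gives $P$.

\begin{lem}\label{lem:markov}
Under $P^A$ and given $\F_t$, the future seen from $(X_t,t)$ has law $P^{A_t}$ for a state $A_t$. Its set is the shift of $H\cup\{(X_s,s):s<t\}$. Its old particles are those of $A$ and those met before $t$. A particle last met at time $s$ is distributed as a random walk from $(X_s,s)$ conditioned to avoid the walker at times $s+1,\dots,t-1$.

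Under $P$ and given $\hF_t$, the future of the particles and of $X$ is likewise described by a state $\widehat A_t$. Its set consists of both paths, and its measures $\mu_i$ are point masses.
\end{lem}

\begin{proof}
Fix a path $\gamma$. Its quenched probability depends only on how the particles visit $\gamma$. Conditioning on a history with path $\gamma$ thus amounts to prescribing the patterns of visits to a deterministic set. Trajectories with different patterns form independent Poisson processes. Those with the empty pattern are unaffected. Those with a given non-empty pattern are, given their number, independent and conditioned on that pattern. Old particles are conditioned individually. No condition involves times after $t-1$, so the Markov property of the particles gives the first assertion. The argument for $\hF_t$ is the same.
\end{proof}

\subsection{Random walk estimates}

Let $p_t$ be the $t$-step law of a particle. By \cite[Theorem 6.2]{E},
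\begin{equation}\label{eq:hk}
p_t^*:=\max_xp_t(x)\le C(1+t)^{-d/2}.
\end{equation}
The next lemma is a variant of \cite[Lemma 4.5]{BV}.

\begin{lem}\label{lem:avoid}
Let $d\ge3$. There is $\delta>0$ such that a random walk with step law $p$ or $p(-\,\cdot)$ avoids, with probability at least $\delta$, any given space-time set with at most two points at each time after its start.
\end{lem}

\begin{proof}
Let $V_n$ be the set of sites that can be reached in $n$ steps while avoiding the given set. The support of $p$ has at least four points, and $|U+V|\ge|U|+|V|-1$ for finite non-empty $U,V\subset\Z^d$. Hence $|V_{n+1}|\ge|V_n|+3-2$, so $|V_n|>n$. The probability of hitting the set after time $n$, summed over the starting points in $V_n$, is at most
\[
2\sum_{t\ge1}\min(1,|V_n|p_t^*)\le C|V_n|^{2/3}.
\]
For some $n$ depending only on $p$, one of these probabilities is therefore at most $1/2$. Take $\delta=\frac12\min\{p(z):p(z)>0\}^n$.
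\end{proof}

\subsection{The density seen from the walker}

Let $\bar N_n=N_n(X_n+\cdot)$. For a configuration $\zeta$, put
\[
D_t(\zeta)=\max_{|x|\le Rt}\Big|\sum_y\zeta(y)p_t(x-y)-\lambda\Big|.
\]
This is the largest deviation of the predicted density at time $t$ among the sites that the walker can reach. We control it scale by scale, an idea going back to \cite{KS}. We use Rosenthal's inequality: for independent centred variables and $q\ge2$,
\[
E\Big|\sum U_i\Big|^q\le C_q\Big[\Big(\sum EU_i^2\Big)^{q/2}+\sum E|U_i|^q\Big].
\]

\begin{lem}\label{lem:density}
Let $d\ge1$, $0<a<\min(d,3)/4$, and let $q$ be large enough. If the particles start from a deterministic configuration $\zeta$, then for all $n,t\ge0$,
\begin{equation}\label{eq:dens}
\|D_t(\bar N_n)\|_q\le C\big(D_{n+t}(\zeta)+(1+t)^{-a}\big),
\end{equation}
with $C$ independent of $\zeta$. Under $P$ we have $\|D_t(\bar N_n)\|_q\le C(1+t)^{-a}$.
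\end{lem}

\begin{proof}
Put $u=n+t$ and, for $0\le s\le n$,
\[
\rho_s(x)=\sum_yN_s(y)p_{u-s}(x-y),\qquad \Delta_s=\max_{|x-X_s|\le R(u-s)}|\rho_s(x)-\lambda|.
\]
Then $\Delta_0=D_u(\zeta)$ and $\Delta_n=D_t(\bar N_n)$, and the balls in the maximum shrink as $s$ grows.

Let $s<s'\le n$ and $\ell=u+1-s'$, and suppose that $u+1-s\le2\ell$. Given everything up to time $s$, the variable $\rho_{s'}(x)$ is a sum of independent terms in $[0,p^*_{\ell-1}]$ with total mean $\rho_s(x)$. For $x$ in the ball at time $s$ this mean is at most $\lambda+\Delta_s$. By Rosenthal's inequality, the conditional $q$-th moment of $|\rho_{s'}(x)-\rho_s(x)|$ is at most $C(p^*_{\ell-1})^{q/2}(1+\Delta_s)^q$. The ball has at most $C\ell^d$ sites. For $q$ so large that $d/4-d/q\ge a$, we obtain
\[
\|\Delta_{s'}\|_q\le\|\Delta_s\|_q+C\ell^{-a}(1+\|\Delta_s\|_q).
\]
Iterating over $\ell=2^j(1+t)$, $j\ge0$, until time $0$ is reached gives
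\[
1+\|\Delta_n\|_q\le(1+\Delta_0)\big(1+C(1+t)^{-a}\big),
\]
which implies \eqref{eq:dens}. Under $P$, Rosenthal's inequality and the same sum over sites give $\|D_u(N_0)\|_q\le C(1+u)^{-a}$. The last assertion follows by conditioning on $N_0$.
\end{proof}

Define
\[
\cK_a(\zeta)=\sup_{t\ge0}(1+t)^aD_t(\zeta),\qquad K_a(A)=E^A\cK_a(N_0).
\]
In particular,
\begin{equation}\label{eq:profile}
|E^AN_t(x)-\lambda|\le K_a(A)(1+t)^{-a}\qquad\text{for }|x|\le Rt.
\end{equation}

\begin{cor}\label{cor:lyap}
Let $d\ge3$ and $0<a<a'<3/4$. For every state $A$ and every $n\ge0$,
\[
E^AK_a(A_n)\le C\big(1+(1+n)^{-(a'-a)/2}K_{a'}(A)\big).
\]
Under $P$, all moments of $K_a(A_n)$ and $K_a(\widehat A_n)$ are bounded uniformly in $n$ and $\tau$.
\end{cor}

\begin{proof}
Bound the supremum in $\cK_a$ by the $\ell^q$ norm, and use \eqref{eq:dens} with exponent $a'$. Starting from $\zeta$, and for $q$ large,
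\begin{align*}
\|\cK_a(\bar N_n)\|_q^q&\le C\sum_{t\ge0}(1+t)^{aq}\Big(\cK_{a'}(\zeta)^q(1+n+t)^{-a'q}+(1+t)^{-a'q}\Big)\\
&\le C\big(1+\cK_{a'}(\zeta)^q(1+n)^{-(a'-a)q/2}\big).
\end{align*}
Under $P$, the last assertion of Lemma \ref{lem:density} gives $\|\cK_a(\bar N_n)\|_q\le C$ in the same way. By Lemma \ref{lem:markov}, $K_a(A_n)$ and $K_a(\widehat A_n)$ are conditional expectations of $\cK_a(\bar N_n)$. Both claims follow.
\end{proof}

\section{The law of large numbers}\label{sec:lln}

\subsection{The zero--one law}

The following argument is that of \cite{HS}, where the environment is static and i.i.d. Only the verification of ergodicity changes.

\begin{proof}[Proof of Lemma \ref{lem:01}]
Let $W^0,W^1$ be two-sided random walks with $W^0_0=W^1_0=0$ and step laws $\alpha(0,\cdot)$, $\alpha(1,\cdot)$, independent of each other and of $\eta$. At $(i,j)\in\Z^2$ draw an arrow to $(i+1,j)$ if $\omega_{i+j}(W^0_i+W^1_j)=0$, and to $(i,j+1)$ otherwise. If the arrows lead from the origin to $(i_n,j_n)$ in $n$ steps, then $X_n=W^0_{i_n}+W^1_{j_n}$ is a version of the walker, and $I_n=j_n$.

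Let $T_{(i,j)}$ shift the increments of $W^0$ by $i$, those of $W^1$ by $j$, and the environment by $(W^0_i+W^1_j,i+j)$. These maps preserve the joint law and translate the arrows.

Let $\Theta(z)$ be the upper limit of $j_n/n$ for the path started at $z$. Paths started on the same antidiagonal cannot cross without merging, so $\Theta(z+(-1,1))\ge\Theta(z)$. The two sides have the same law, hence they are almost surely equal. Since $\Theta$ is also constant along each path, it is almost surely the same at all points of $\Z^2$. In particular $\Theta(0)$ is invariant under $T=T_{(1,1)}$.

It remains to show that $T$ is mixing. Let $f,g$ be bounded functions of finitely many increments and finitely many values of $\omega$. Given $W=(W^0,W^1)$, the functions $f$ and $g\circ T^n$ depend on $\omega$ in two sets of bounded size, at time distance at least $2n-C$. By \eqref{eq:hk}, the trajectories visiting both sets have intensity $O(n^{-d/2})$. So the conditional covariance tends to zero uniformly. For large $n$, the conditional means given $W$ depend on disjoint sets of increments and are independent. Thus $T$ is mixing, and $\Theta(0)$ is constant. The lower limit is treated in the same way.
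\end{proof}

\subsection{Ladder times}

\begin{proof}[Proof of Proposition \ref{prop:ladder}]
Call $h(x,t)=e\cdot x-wt$ the \emph{height} of $(x,t)$. Rescale $(e,w)$ so that $|Z_{t+1}-Z_t|\le1$. Since $w>e\cdot b$, there is $\vartheta>0$ with
\[
\varrho:=\sum_zp(z)e^{\vartheta(e\cdot z-w)}<1.
\]
Call $t$ a \emph{ladder time} if $Z_t=\max_{s\le t}Z_s$. For $M,L\in\N$ let
\[
E_t(M,L)=\{Z_{t+s}\ge Z_t-M\text{ for all }0\le s\le L\}.
\]
By assumption, $P(E_0(M,L))\to0$ as $L\to\infty$. We use $\hF_t$ with $\tau=\infty$.

\emph{Step 1: few particles are ahead of the walker.} Put
\[
G_t=\sum_Ye^{\vartheta(h(Y_{t-1},t-1)-Z_t)/2},\qquad V_s=\sum_Y\sum_{r\ge s}e^{\vartheta(h(Y_r,r)-Z_s)/2}.
\]
The first sum runs over the particles met before $t$, and the second over those first met at time $s$. The sum of $G_t$ over the ladder times $t<n$ is at most $\sum_{s<n}V_s$.

Condition on the path up to time $s$ and on the entire trajectories of the particles met earlier. As in Lemma \ref{lem:markov}, the particles first met at time $s$ are Poisson in number, with mean at most $\lambda$, and move on independently. So $(V_s)$ is dominated by an i.i.d.\ sequence with mean at most $C_0=\lambda/(1-\sqrt\varrho)$. Consequently, for every $g>0$, the ladder times with $G_t>g$ almost surely have upper density at most $C_0/g$.

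\emph{Step 2: the environment ahead is almost fresh.} Let $t$ be a ladder time with $G_t\le g$, and let $A=\widehat A_t$. Its set $H$ has at most one point at each time, of height at most $0$. Its old particles have deterministic heights $y_i$ at time $-1$, with $\sum_ie^{\vartheta y_i/2}\le g$.

The event $E_0(M,L)$ depends on the environment only in $\Lambda=\{(x,s):s\ge0,\ h(x,s)\ge-M\}$. By the maximal inequality for the supermartingale $e^{\vartheta h}$, a particle at height $y$ at time $-r$ visits $\Lambda$ with probability at most $\varrho^re^{\vartheta(y+M)}$. Given $\eps>0$, we pass from $P^A$ to $P$ in three moves.
\begin{itemize}
\item Delete the old particles with $y_i<-M'$. The probability that one of them visits $\Lambda$ is at most $ge^{\vartheta M-\vartheta M'/2}$, which is below $\eps$ for a suitable $M'=M'(M,g,\eps)$. At most $ge^{\vartheta M'/2}$ old particles remain.
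\item Inside $\Lambda$, removing the trajectories that visit $H$ is the same as conditioning $\eta$ to have no trajectory visiting both $H$ and $\Lambda$. This event has probability at least $\exp(-\lambda e^{\vartheta M}/(1-\varrho))$.
\item Adding $k_y$ particles at each site $y$ at time $-1$ changes the law of the later Poisson environment by the density
\[
\prod_y\lambda^{-k_y}N_{-1}(y)(N_{-1}(y)-1)\cdots(N_{-1}(y)-k_y+1).
\]
Its $L^2$ norm is bounded in terms of $\sum_yk_y$.
\end{itemize}
By the Cauchy--Schwarz inequality,
\[
P^A(E_0(M,L))\le\eps+C(M,g,\eps)\,P(E_0(M,L))^{1/2}.
\]
Take $g=C_0/\eps$, and choose $L=L(M,\eps)\ge M$ so that the right side is at most $2\eps$. The event $E_t(M,L)$ is $\hF_{t+L}$-measurable. The martingale strong law, applied along each residue class modulo $L$, and Step 1 give almost surely
\begin{equation}\label{eq:few}
\limsup_{n\to\infty}\frac1n\#\{t<n: t\text{ is a ladder time and }E_t(M,L)\text{ occurs}\}\le3\eps.
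\end{equation}

\emph{Step 3: counting.} Let $T_k=\min\{t:Z_t\ge k\}$. We may assume that all $T_k$ are finite. They are distinct ladder times with $Z_{T_k}\in[k,k+1)$. Put $g_j=T_{j+1}-T_j$.

If $E_{T_k}(M,L)$ fails, then $Z_s<k+1-M$ for some $s\in(T_k,T_k+L]$. Let $T_j\le s<T_{j+1}$. Then $k\le j\le k+L$, and the climb to level $j+1$ forces $g_j>j-k+M$. So $g_j\ge M$, and each such $j$ accounts for at most $2\min(g_j,L)$ values of $k$. With \eqref{eq:few} we get, as $N\to\infty$,
\begin{equation}\label{eq:count}
N\le L+(3\eps+o(1))T_N+2\sum_{j<N}\one\{g_j\ge M\}\min(g_j,L).
\end{equation}

Let $1/\eps\in\N$, and define $M_1=1$, $L_i=L(M_i,\eps)$ and $M_{i+1}=L_i/\eps$. For every $N$ there is $i\le1/\eps$ such that the gaps $g_j\in[M_i,M_{i+1})$ with $j<N$ add up to at most $\eps T_N$. The gaps $g_j\ge M_{i+1}$ satisfy $\min(g_j,L_i)\le\eps g_j$. Applying \eqref{eq:count} with $(M_i,L_i)$ gives $\limsup N/T_N\le7\eps$. Hence $N/T_N\to0$, and so $\limsup Z_n/n\le0$.
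\end{proof}

\section{Polynomial mixing for the local environment process}\label{sec:mix}

Throughout this section $d\ge3$ and $K=K_{2/3}$. We write $\KL(\cdot\|\cdot)$ for relative entropy.

\subsection{First meetings}

The \emph{observation} $O_t$ is the history up to time $t$ with the distinction between old and other particles erased. Let $Q^A$ be the law of the sequence $(O_t)$ under $P^A$, and $Q^A_t$ the law of $O_t$. We omit $A$ for the empty state. The observations determine $\xi$.

Fix a path $\gamma$ with $\gamma_0=0$ and steps in $\cR$. Let $k_t$ be the number of particles whose first visit to $\gamma$ at a non-negative time occurs at time $t$. Let $\ob$ be a value of $O_t$ with path $\gamma$. By the Markov property at the first visits,
\begin{equation}\label{eq:fact}
Q^A_t(\ob)=w(\ob)\,P^A(k_0,\dots,k_{t-1}\text{ take the values prescribed by }\ob),
\end{equation}
where $w$ does not depend on $A$. Similarly, the law of $k_t$ given $O_t=\ob$ is its law for the fixed path $\gamma$ given $k_0,\dots,k_{t-1}$.

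For fixed $\gamma$, the $k_t$ are independent $\Poi(\beta_t)$ variables under $P$. Here $\beta_t/\lambda$ is the probability that a backward walk from $(\gamma_t,t)$ avoids the earlier part of $\gamma$. Under $P^A$,
\[
k_t=k_t^0+\sum_i\one\{T_i=t\},
\]
where $T_i$ is the first visit time of the old particle $Y^i$, $k^0_t\sim\Poi(\beta^A_t)$, and all these variables are independent. In $\beta^A_t$ the backward walk must also avoid $H$. It hits $H$ with probability at most $2\sum_{r>t}p^*_r$. Put $q_i(t)=P^A(T_i=t)$ and $\pi_i(t)=P^A(T_i=t\mid T_i\ge t)$. By \eqref{eq:hk} and Lemma \ref{lem:avoid}, uniformly in $\gamma$ and $A$,
\begin{align}
&\lambda\delta\le\beta^A_t\le\beta_t\le\lambda, &&\beta_t-\beta_t^A\le C(1+t)^{-1/2},\label{eq:beta}\\
&q_i(t)\le C(1+t)^{-3/2}, &&\pi_i(t)\le\min\{1-\delta,\ q_i(t)/\delta\}.\label{eq:pi}
\end{align}
Let $\cS_t=\{i:T_i<t\}$. Given $\cS_t$ and $k_0,\dots,k_{t-1}$, the variable $k_t$ is the sum of independent $\Poi(\beta^A_t)$ and $\Ber(\pi_i(t))$ variables, $i\notin\cS_t$.

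\begin{lem}\label{lem:one}
Let $\lambda\delta\le\beta'\le\beta\le\lambda$ and $\pi_i\le1-\delta$. Let $\mu$ be the law of a sum of independent $\Poi(\beta')$ and $\Ber(\pi_i)$ variables. Put $\bar\pi=\sum_i\pi_i$, $\Delta=\beta'+\bar\pi-\beta$ and $r=\max(\bar\pi,\beta-\beta')$, so that $|\Delta|\le r$. Then:
\begin{itemize}
\item[i)] $\KL(\mu\|\Poi(\beta))\le Cr^2$;
\item[ii)] if $r\le r_0$, then $\KL(\Poi(\beta)\|\mu)\le C(r_0)(\Delta^2+r^4)$.
\end{itemize}
\end{lem}

\begin{proof}
i) We have $\KL(\Ber(x)\|\Poi(x))=(1-x)\log(1-x)+x\le x^2$. Therefore $\KL(\mu\|\Poi(\beta'+\bar\pi))\le\sum_i\pi_i^2$. The log-ratio of two Poisson mass functions is affine, and $\mu$ has mean $\beta'+\bar\pi$. So replacing $\Poi(\beta'+\bar\pi)$ by $\Poi(\beta)$ adds $\KL(\Poi(\beta'+\bar\pi)\|\Poi(\beta))\le\Delta^2/\beta$.

ii) Let $f$ be the mass function of $\Poi(\beta')$. Let $B$ be an $\N_0$-valued variable with mean $x\le r_0$ and $P(B=j)\le x^j/j!$ for all $j$. Then $P(B=1)=x+O(x^2)$ and $P(B=0)=1-x+O(x^2)$. The mass function $f_B$ of the independent sum of $B$ and a $\Poi(\beta')$ variable thus satisfies
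\[
\frac{f_B(k)}{f(k)}=\sum_{j\le k}P(B=j)\frac{k!}{(k-j)!\,\beta'^j}=1+x\Big(\frac k{\beta'}-1\Big)+O(x^2C^k).
\]
This applies both to the Bernoulli sum, for which $f_B=\mu$, and to $B\sim\Poi(\beta-\beta')$, for which $f_B=\Poi(\beta)$. Moreover $\mu(k)\ge f(k)\prod_i(1-\pi_i)\ge e^{-r_0/\delta}f(k)$. Relative entropy is bounded by the $\chi^2$ divergence, so
\[
\KL(\Poi(\beta)\|\mu)\le C\sum_kf(k)\big(\Delta^2(k/\beta'-1)^2+r^4C^{2k}\big)\le C(\Delta^2+r^4).\qedhere
\]
\end{proof}

\subsection{The entropy estimate}

\begin{lem}\label{lem:entropy}
If $K(A)\le L$, then for all $0\le m\le n$,
\[
E_Q\Big[\KL\big(Q_n(\cdot\mid O_m)\,\big\|\,Q^A_n(\cdot\mid O_m)\big)\Big]\le C(L)(1+m)^{-1/6}.
\]
\end{lem}

\begin{proof}
Constants may depend on $L$. By \eqref{eq:fact} and the chain rule, the left side equals $\sum_{t=m}^{n-1}h_t$, where
\[
h_t=E_Q\Big[\KL\big(\Poi(\beta_t)\,\big\|\,P^A(k_t\in\cdot\mid k_0,\dots,k_{t-1})\big)\Big].
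\]
Here the conditional law is computed for a fixed path, and then evaluated at the observed path and counts. It suffices to show that $h_t\le C(1+t)^{-7/6}$. We need three estimates for a fixed path $\gamma$.

First, the expected number of old particles at $(\gamma_t,t)$ equals $E^AN_t(\gamma_t)-\lambda$ plus $\lambda$ times the probability that a backward walk from there hits $H$. By \eqref{eq:profile},
\begin{equation}\label{eq:e1}
\sum_iq_i(t)\le C(1+t)^{-1/2}.
\end{equation}

Second, let $\psi(s,t)\le p^*_{t-s}$ be the probability that a particle at $(\gamma_s,s)$ next visits $\gamma$ at time $t$. Decomposing according to the previous visit gives
\[
E^Ak_t=E^AN_t(\gamma_t)-\sum_{0\le s<t}\psi(s,t)E^AN_s(\gamma_s).
\]
Subtract the same identity for the empty state and use \eqref{eq:profile}. This yields
\begin{equation}\label{eq:e2}
\begin{split}
\Big|\beta^A_t+\sum_iq_i(t)-\beta_t\Big|&\le L(1+t)^{-2/3}+C\sum_{s<t}(1+s)^{-2/3}(t-s)^{-3/2}\\
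&\le C(1+t)^{-2/3}.
\end{split}
\end{equation}

Third, we claim that for $s<t$,
\begin{equation}\label{eq:e3}
P^A(T_i=s\mid k_0,\dots,k_{t-1})\le\frac{q_i(s)\,k_s}{\lambda\delta^2}.
\end{equation}
Consider an outcome of $(k^0_u)_{u<t}$ and $(T_j\wedge t)_j$ with $T_i=s$. Change $T_i\wedge t$ to $t$, and increase $k_s^0$ by one. This map is injective and preserves $k_0,\dots,k_{t-1}$. The ratio of the original probability to the new one is
\[
\frac{q_i(s)}{P^A(T_i\ge t)}\cdot\frac{k_s^0+1}{\beta^A_s}\le\frac{q_i(s)k_s}{\lambda\delta^2},
\]
which proves \eqref{eq:e3}.

By convexity of relative entropy, we may bound $h_t$ by conditioning further on $\cS_t$ and averaging over its conditional law under $P^A$. Apply Lemma \ref{lem:one}ii) with $\beta'=\beta^A_t$, $\beta=\beta_t$ and $\bar\pi=\sum_{i\notin\cS_t}\pi_i(t)$. By \eqref{eq:beta}, \eqref{eq:pi} and \eqref{eq:e1}, we have $r\le C(1+t)^{-1/2}$. Since $\pi_i(t)-q_i(t)=\pi_i(t)P^A(T_i<t)$, the bounds \eqref{eq:pi}--\eqref{eq:e2} give
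\begin{align*}
|\Delta|&\le C(1+t)^{-2/3}+\sum_{i\in\cS_t}\pi_i(t)+\sum_i\pi_i(t)P^A(T_i<t)\\
&\le C(1+t)^{-2/3}+C(1+t)^{-3/2}|\cS_t|.
\end{align*}
By \eqref{eq:e1} and \eqref{eq:e3}, the conditional mean of $|\cS_t|$ is at most $C\sum_{s<t}(1+s)^{-1/2}k_s$. Since $E_Qk_s\le\lambda$, its $Q$-expectation is at most $C(1+t)^{1/2}$. So $|\Delta|$ has mean at most $C(1+t)^{-2/3}$. Finally $\Delta^2\le r|\Delta|$, and therefore $h_t\le C(1+t)^{-7/6}$.
\end{proof}

\subsection{Coupling}

\begin{lem}\label{lem:couple}
For every $L$ there are $\eps_0>0$ and $C$ with the following property. If $K(A),K(B)\le L$ and $m\ge1$, then there is a measure $\nu\le Q^A_m\wedge Q^B_m$ of mass at least $\eps_0$ such that
\[
\sum_\ob\nu(\ob)\,\big\|Q^A(\cdot\mid O_m=\ob)-Q^B(\cdot\mid O_m=\ob)\big\|_{TV}\le Cm^{-1/12}.
\]
\end{lem}

\begin{proof}
Let $f^A=Q^A_m/Q_m$ on the support of $Q_m$. Lemma \ref{lem:entropy} gives $E_Q\log(1/f^A)\le C$, while $E_Q\log^+f^A\le E_Qf^A\le1$. Hence $Q(f^A<2\eps_0)\le1/4$ for some $\eps_0=\eps_0(L)\in(0,1/2)$, and likewise for $B$. Let $\nu$ be $2\eps_0Q_m$ restricted to $\{f^A\wedge f^B\ge2\eps_0\}$. Its mass is at least $\eps_0$.

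By Lemma \ref{lem:entropy} and the inequalities of Pinsker and Jensen, letting $n\to\infty$,
\[
E_Q\|Q(\cdot\mid O_m)-Q^A(\cdot\mid O_m)\|_{TV}\le Cm^{-1/12}.
\]
The same holds for $B$. Since $\nu\le Q_m$, the triangle inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
Let $K'=K_{0.7}$ and $K''=K_{0.74}$. We first show that, for all states $A$ and $B$,
\begin{equation}\label{eq:AB}
\|P^A(\xi_{[n,\infty)}\in\cdot)-P^B(\xi_{[n,\infty)}\in\cdot)\|_{TV}\le Cn^{-c}(1+K''(A)+K''(B)).
\end{equation}
For $n$ large let $J=\lceil\log^2n\rceil$ and $m=\lfloor n/(2J)\rfloor$. Call a state \emph{fair} if $K'\le m^{1/60}$. By Corollary \ref{cor:lyap} there is $L$, independent of $n$, such that a fair state leads after $m$ steps to a state with $K\le L$ with probability at least $1/2$. By the same corollary, for every $s\ge0$,
\begin{equation}\label{eq:fair}
P^A(A_s\text{ is not fair})\le Cm^{-1/60}(1+K''(A)).
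\end{equation}

Couple $P^A$ and $P^B$ in $J$ rounds of length $2m$. In the first half of a round the two copies run independently, reaching states $A'$ and $B'$. Unless both satisfy $K\le L$, they also run independently in the second half. If both do, we restart the observations from $A'$ and $B'$ and use the measure $\nu$ of Lemma \ref{lem:couple}.
\begin{itemize}
\item With probability equal to the mass of $\nu$, the round is a \emph{success}. We draw a common $\ob$ from $\nu$, normalised, and couple $Q^{A'}(\cdot\mid\ob)$ and $Q^{B'}(\cdot\mid\ob)$ maximally. No further rounds are played.
\item Otherwise, we draw the two observations of length $m$ from $Q_m^{A'}-\nu$ and $Q_m^{B'}-\nu$, normalised.
\end{itemize}
In either case each history is completed according to its conditional law given its observations. By Lemma \ref{lem:markov}, both copies have the correct laws.

A round that starts from two fair states succeeds with probability at least $\eps_0/4$. The probability that a given round succeeds but the observations later differ is at most $Cm^{-1/12}$. With \eqref{eq:fair}, the left side of \eqref{eq:AB} is therefore at most
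\[
(1-\eps_0/4)^J+CJm^{-1/12}+CJm^{-1/60}(1+K''(A)+K''(B)).
\]
This proves \eqref{eq:AB}.

Now take $B$ empty and $A=A_t$, and average under $P$ using Corollary \ref{cor:lyap}. The laws of $\xi_{[t+n,\infty)}$ and $\xi_{[n,\infty)}$ are then within $Cn^{-c}$ of each other, for all $t$. So they converge in total variation to a law $P^*$, which is shift invariant. By \eqref{eq:AB}, $\phi_t(n)\le Cn^{-c}(1+K''(A_t))$, and similarly with $\widehat A_t$ for the extended history. The moment bounds of Corollary \ref{cor:lyap} finish the proof.
\end{proof}

\section{Large deviations}\label{sec:ld}

\begin{proof}[Proof of Theorem \ref{thm:main}b)]
Fix $\eps>0$ and let $E_L=\{|S_{0,L}|>\eps L\}$.

\emph{Step 1: superpolynomial decay.} Split $[0,L]$ into blocks of length $\ell=\lfloor\sqrt L\rfloor$ and a shorter remainder, and put $m=\lceil\sqrt\ell\,\rceil$. We have $|E[S_{t,\ell}\mid\F_t]|\le C(m+\ell\phi_t(m))$. By \eqref{eq:typ}, this is at most $\eps\ell/4$ for all blocks, outside an event of probability $C_qL^{-q}$. Azuma's inequality for the centred block increments then gives $P(E_L)\le C_qL^{-q}$ for every $q$.

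\emph{Step 2: the past costs only $\log L$ in entropy.} Put $\kappa_0=0$ and
\[
\kappa_n=\max_{1\le r\le n}\frac1r\sum_{s=n-r}^{n-1}N_s(X_s).
\]
Consider the state $A_n$ under $P$. By Lemmas \ref{lem:markov} and \ref{lem:avoid}, a particle last met at time $s$ is at any given site at time $n+t$ with conditional probability at most $p^*_{n+t-s}/\delta$. Summation by parts gives
\[
\sum_iq_i(t)\le C\sum_{s<n}N_s(X_s)(1+t+n-s)^{-3/2}\le C\kappa_n(1+t)^{-1/2}.
\]
The chain rule, convexity, \eqref{eq:beta}, \eqref{eq:pi} and Lemma \ref{lem:one}i) now yield
\[
\KL(Q^{A_n}_L\|Q_L)\le C(1+\kappa_n^2)\sum_{t<L}(1+t)^{-1}.
\]
Recall the entropy inequality $\mu(E)\log(1/\mu'(E))\le\KL(\mu\|\mu')+\log2$. By Step 1, $\log(1/P(E_L))/\log L\to\infty$. So for every $\kappa$ there is $L$ such that, for all $n$,
\begin{equation}\label{eq:cond}
P(|S_{n,L}|>\eps L\mid\F_n)\le\eps+\one\{\kappa_n>\kappa\}.
\end{equation}

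\emph{Step 3: $\kappa_n$ is rarely large.} Fix a path $\gamma$ of length $n$. The number of particles visiting it is Poisson with mean at most $\lambda n$. By Lemma \ref{lem:avoid}, their numbers of visits are dominated by independent geometric variables. Hence $E\exp(\vartheta\sum_{s<n}N_s(\gamma_s))\le e^{Cn}$ for some $\vartheta>0$. A union bound over the $|\cR|^n$ paths gives $C_1$ such that $\sum_{s<n}N_s(X_s)\le C_1n$ with probability at least $1-e^{-n}$. On this event, the Hardy--Littlewood maximal inequality gives
\[
\#\{t<n:\kappa_t>\kappa\}\le Cn/\kappa.
\]
Fix $\kappa$ so that this is at most $\eps n$, and then $L$ as in \eqref{eq:cond}.

Apply Azuma's inequality along each residue class modulo $L$. With probability at least $1-Ce^{-cn}$, at most $3\eps n$ times $t<n$ satisfy $|S_{t,L}|>\eps L$. Since
\[
S_{0,n}=L^{-1}\sum_{t<n}S_{t,L}+O(L),\qquad |S_{t,L}|\le2RL,
\]
we then have $|S_{0,n}|\le(1+6R)\eps n+O(L)$. As $\eps$ is arbitrary, the proof is complete.
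\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}c)]
By Lemma \ref{lem:density}, there is $\ell$ with $P(D_\ell(\bar N_t)\le\lambda/2)\ge1/2$ for all $t$. From time $t$ on, let $X$ follow an independent $\alpha(0,\cdot)$-walk until it first stands on an occupied site. On the event just described, the position of that independent walk after $\ell$ steps is occupied with conditional probability at least $1-e^{-\lambda/2}$. So $E[I_{t+\ell+1}-I_t]\ge(1-e^{-\lambda/2})/2$ for all $t$. By \eqref{eq:XI}, $v\neq b$.

Now use the same construction from time $0$, and call the independent walk $W$. Given $W$, no particle visits it before time $n$ with probability $\exp(-\sum_{s<n}\beta_s)$, where $\beta_s$ is defined as in Section \ref{sec:mix} for the path $W$. On this event $X_n=W_n$.

The quantity $E\beta_s/\lambda$ is the probability that the difference of the two time-reversed walks does not return to $0$ within $s$ steps. This difference has mean zero and finite range, so it is recurrent for $d\le2$. Thus $\sum_{s<n}\beta_s=o(n)$ in probability. Since also $W_n/n\to b$, the lower bound follows.
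\end{proof}

\section{The functional central limit theorems}\label{sec:clt}

Let $d\ge3$. We use the variance recursion of Ibragimov \cite{I} and the dyadic martingale approximation of \cite{MW,PU}. We give the details because our process is neither stationary nor uniformly mixing.

\subsection{Variance bounds}

Let $\sigma_n=\sup_t\|S_{t,n}\|_2$. For a unit vector $e$, let
\[
s_n=s_n(e)=\lim_{t\to\infty}\|e\cdot S_{t,n}\|_2\le\sigma_n,
\]
which is the corresponding norm under $P^*$. For probability measures $\mu$ and $\mu'$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\mu(f)-\mu'(f)|^2\le2\|\mu-\mu'\|_{TV}\big(\mu(f^2)+\mu'(f^2)\big).
\end{equation}
Let $\eps\in(0,1)$ and $m=\lceil n^\eps\rceil$. Then $|S_{t,n}-S_{t+m,n}|\le Cm$, and $S_{0,n}$ is centred under $P^*$. Apply \eqref{eq:CS} on the event $\{\phi_t(m)\le m^{-c}\}$. By \eqref{eq:typ} its complement has probability $O(n^{-2})$. We obtain
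\begin{equation}\label{eq:mean}
\|E[e\cdot S_{t,n}\mid\F_t]\|_2\le C_\eps\Big(n^\eps+n^{-c\eps}\big(\|e\cdot S_{t+m,n}\|_2+s_n\big)\Big),
\end{equation}
and the same bound for $\hF_t$.

Let $r_n$ be the supremum of $\|E[S_{t,n}\mid\F_t]\|_2$ and $\|E[S_{t,n}\mid\hF_t]\|_2$ over $t$ and $\tau$. Taking $\eps=1/4$ and expanding $|S_{t,n}+S_{t+n,n}|^2$ gives
\[
r_n\le C(n^{1/4}+n^{-c}\sigma_n),\qquad\sigma_{2n}^2\le2\sigma_n^2+2\sigma_nr_n.
\]
So $y_k=1+2^{-k}\sigma_{2^k}^2$ satisfies $y_{k+1}\le(1+C2^{-ck})y_k$ and is bounded. Hence, for dyadic $n$,
\begin{equation}\label{eq:var}
\sigma_n\le C\sqrt n,\qquad r_n\le Cn^{1/2-c}.
\end{equation}
The matrices $\Sigma_n=n^{-1}E^*[S_{0,n}S_{0,n}^\top]$ satisfy $|\Sigma_{2n}-\Sigma_n|\le C\sigma_nr_n/n$. They therefore converge along dyadic $n$ to a matrix $\Sigma$, with $|\Sigma_n-\Sigma|\le Cn^{-c}$.

\subsection{Martingale approximation}

Call a filtration $(\cH_t)$ \emph{admissible} if $X$ is adapted to it and, for some $C,c>0$,
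\[
\sup_t\|E[S_{t,n}\mid\cH_t]\|_2\le Cn^{1/2-c}\qquad\text{for all dyadic }n.
\]
By \eqref{eq:var}, both $(\F_t)$ and $(\hF_t)$ are admissible.

\begin{lem}\label{lem:mart}
Let $(\cH_t)$ be admissible, $\tau\ge0$, and let $\ell\le n$ be dyadic. Put $t_j=\tau+j\ell$ and $U^\ell_j=E[S_{t_j,\ell}\mid\cH_{t_j}]$. Then
\[
a_\ell:=\Big\|\max_{k\le n/\ell}\Big|\sum_{j<k}U^\ell_j\Big|\Big\|_2\le C\sqrt n\,\ell^{-c}.
\]
\end{lem}

\begin{proof}
We have $U^\ell_{2j}+U^\ell_{2j+1}=U_j^{2\ell}+d_j$, where the $d_j=U^\ell_{2j+1}-E[U^\ell_{2j+1}\mid\cH_{t_{2j}}]$ are martingale differences. Apply Doob's inequality to their sums, and bound a possible unpaired term by $(\sum_j|U_j^\ell|^2)^{1/2}$. This gives $a_\ell\le a_{2\ell}+C\sqrt{n/\ell}\,\ell^{1/2-c}$. Sum over dyadic scales and use $a_n\le Cn^{1/2-c}$.
\end{proof}

\begin{prop}\label{prop:fclt}
Under $P$, $B^n$ converges in law to Brownian motion with covariance $\Sigma$. If $\cH_t=\sigma(\omega,X_0,\dots,X_t)$ is admissible, then the same holds under $P_\omega$ for almost every $\omega$.
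\end{prop}

\begin{proof}
In the annealed case take $\cH_t=\F_t$. Let $n$ be dyadic, and let $\ell\in[n^\eps,2n^\eps)$ be dyadic, with $\eps>0$ small. The martingale differences $M_j=S_{j\ell,\ell}-U^\ell_j$ are bounded by $4R\ell=o(\sqrt n)$. By Lemma \ref{lem:mart},
\begin{equation}\label{eq:f1}
E\sup_{s\le1}\Big|B^n_s-n^{-1/2}\sum_{j<\lfloor sn/\ell\rfloor}M_j\Big|\le Cn^{-c}.
\end{equation}

Put $V_j=S_{j\ell,\ell}S_{j\ell,\ell}^\top$. By \eqref{eq:var} and admissibility, $E|M_jM_j^\top-V_j|\le C\ell^{1-c}$. By Theorem \ref{thm:mix}, for $i<j$,
\[
E\big|E[V_j\mid\F_{(i+1)\ell}]-\ell\Sigma_\ell\big|\le C\ell^2(j-i)^{-c}.
\]
Hence $E|\sum_{j<k}(V_j-\ell\Sigma_\ell)|^2\le C\ell^4k^{2-c}$. If $\eps$ is small enough, it follows that for all $s\le1$,
\begin{equation}\label{eq:f2}
E\Big|n^{-1}\sum_{j<\lfloor sn/\ell\rfloor}M_jM_j^\top-s\Sigma\Big|\le Cn^{-c}.
\end{equation}

Martingales started at zero, whose jumps tend to zero uniformly and whose quadratic variations converge in probability to $s\Sigma$ for each $s$, converge in law to Brownian motion with covariance $\Sigma$ \cite[Theorem 7.1.4]{EK}. This proves annealed convergence along dyadic $n$.

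In the quenched case the $M_j$ are martingale differences under $P_\omega$. The bounds \eqref{eq:f1} and \eqref{eq:f2} are summable over dyadic $n$. So for almost every $\omega$ the corresponding $P_\omega$-expectations tend to zero, for all rational $s$. By monotonicity of the quadratic variation this suffices, and the same theorem applies.

Finally, $B^n_s=(n'/n)^{1/2}B^{n'}_{sn/n'}$ for dyadic $n'\in[n,2n)$. Passing to subsequences along which $n/n'$ converges, and using Brownian scaling, extends both statements to all $n$.
\end{proof}

\subsection{The quenched theorem}

As in \cite{BS,RS}, we compare two walkers in the same environment.

\begin{proof}[Proof of Theorem \ref{thm:clt}b)]
We verify that $\cH_t=\sigma(\omega,X_0,\dots,X_t)$ is admissible. Let $X'$ split from $X$ at time $\tau$, and use primes for its increments. Then
\[
\|E[S_{\tau,n}\mid\cH_\tau]\|_2^2=E[S_{\tau,n}\cdot S'_{\tau,n}].
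\]
Apply Lemma \ref{lem:mart} to both walkers with the filtration $(\hF_t)$. Let $M_j$ and $M_j'$ be their centred block increments. By \eqref{eq:var} and orthogonality,
\[
E[S_{\tau,n}\cdot S'_{\tau,n}]=\sum_{j<n/\ell}E[M_j\cdot M_j']+O(n\ell^{-c}).
\]

During block $j$, a walker can only meet particles that at time $t_j-1$ are within distance $2R\ell$ of its position at time $t_j$. If $|X_{t_j}-X'_{t_j}|>4R\ell$, these two balls are disjoint. Given $\hF_{t_j}$, the particles at time $t_j-1$ form a Poisson field plus a deterministic configuration. So $M_j$ and $M_j'$ are then conditionally independent and centred. Therefore
\[
\Big|\sum_jE[M_j\cdot M'_j]\Big|\le C\ell^2\sum_{t=\tau}^{\tau+n-1}P(|X_t-X_t'|\le4R\ell).
\]

Choose a unit vector $e\perp u_1-u_0$. For $t\ge\tau$, $Z_t=e\cdot(X_t-X'_t)$ is a martingale started at $0$, with steps at most $2R$. Its conditional variances are bounded below, because the walker is truly $d$-dimensional. Let $f$ satisfy $f(0)=f'(0)=0$ and $f''=\one_{[-6R\ell,6R\ell]}$, so that $0\le f(z)\le6R\ell|z|$. Then $Ef(Z_{t+1})-Ef(Z_t)\ge cP(|Z_t|\le4R\ell)$. The last sum of probabilities is thus at most $C\ell\,E|Z_{\tau+n}|\le C\ell\sqrt n$.

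Altogether,
\[
\|E[S_{\tau,n}\mid\cH_\tau]\|_2^2\le C(n\ell^{-c}+\ell^3\sqrt n),
\]
uniformly in $\tau$. Taking $\ell$ of order $n^{1/8}$ proves admissibility, and Proposition \ref{prop:fclt} applies.
\end{proof}

\subsection{The covariance matrix}

\begin{proof}[Proof of Theorem \ref{thm:clt}a)]
Convergence was shown in Proposition \ref{prop:fclt}. If $e\cdot z$ is constant on $\cR$, then $e\cdot X_n$ is deterministic and $e^\top\Sigma e=0$. Suppose now, for a contradiction, that $e^\top\Sigma e=0$ for a unit vector $e$ while $e\cdot z\ne e\cdot z'$ for some $z,z'\in\cR$.

\emph{Step 1: the variance grows slowly.} Let $\eps=1/100$. Letting $t\to\infty$ in \eqref{eq:mean}, used with $\eps/2$, gives
\[
|s_{2n}^2-2s_n^2|\le Cs_n(n^{\eps/2}+n^{-c}s_n).
\]
If $s_n\ge n^\eps$ for a sufficiently large dyadic $n$, then $s_{2n}^2\ge2s_n^2(1-Cn^{-c})$, and in particular $s_{2n}\ge(2n)^\eps$. Iterating would give $e^\top\Sigma e>0$. So $s_n\le Cn^\eps$ for dyadic $n$, and then for all $n$ by subadditivity.

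\emph{Step 2: some block carries little information.} Fix a large $n$ and put $m=\lfloor\sqrt n\rfloor$. Choose $T$ so that $\|e\cdot S_{t,k}\|_2\le Cn^\eps$ for all $t\ge T$ and $k\le n$. Let $Y=e\cdot S_{T,n}$ and $Y_t=E[Y\mid\F_t]$. The interval $[T,T+n]$ contains at least $c\sqrt n$ disjoint blocks of length $m+1$. By orthogonality, one of them, say $[t,t+m+1]$, satisfies $\|Y_{t+m+1}-Y_t\|_2\le Cn^{\eps-1/4}$.

Let $\ob$ be the observation of length $m$ restarted at time $t+1$, and let $\widetilde Y=E[Y\mid\F_{t+1},\ob]$. Since $\ob$ is $\F_{t+m+1}$-measurable,
\begin{equation}\label{eq:small}
\|\widetilde Y-Y_t\|_2\le Cn^{\eps-1/4}.
\end{equation}

\emph{Step 3: changing one jump.} Take two copies of the process with the same history up to time $t$. Let them make the next step independently, reaching states $A$ and $B$.

Given $\F_t$, the site $X_t$ is occupied with probability at least $1-e^{-\lambda\delta}$. If $K(A_t)$ is bounded by a constant, it is also vacant with probability bounded below, by \eqref{eq:pi} and \eqref{eq:e1}. By Corollary \ref{cor:lyap}, there are therefore $c_1>0$ and $L$, independent of $n$ and $t$, such that with probability at least $c_1$ the two jumps are $z$ and $z'$ and $K(A),K(B)\le L$.

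On that event, couple the next $m$ observations using $\nu$ from Lemma \ref{lem:couple}. The event $G$ that this coupling is a success has probability at least $c_1\eps_0$. On $G$, the two versions of $\widetilde Y$ differ by
\[
e\cdot(z-z')+E^A[e\cdot S_{0,n'}\mid\ob]-E^B[e\cdot S_{0,n'}\mid\ob],\qquad n'=T+n-t-1.
\]
By \eqref{eq:CS}, Lemma \ref{lem:couple} and the Cauchy--Schwarz inequality, the absolute difference of the two conditional expectations has integral over $G$ at most
\[
Cm^{-1/24}\|e\cdot S_{t+1,n'}\|_2\le Cn^{\eps-1/48}.
\]
The copies share the value $Y_t$. Hence \eqref{eq:small} gives
\[
c_1\eps_0\,|e\cdot(z-z')|\le Cn^{\eps-1/4}+Cn^{\eps-1/48}.
\]
The right side tends to zero as $n\to\infty$, which is the desired contradiction.
\end{proof}

\end{document}
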